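\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}

\def\CC{\mathbb C}\def\RR{\mathbb R}\def\kk{\mathbf k}
\def\Fc{\mathcal F}\def\Gc{\mathcal G}\def\Hc{\mathcal H}
\def\Kc{\mathcal K}\def\Lc{\mathcal L}\def\Pc{\mathcal P}
\def\Sc{\mathcal S}\def\Tc{\mathcal T}
\def\on{\operatorname}\def\eps{\varepsilon}
\def\Perv{\on{Perv}}\def\Flag{\on{Flag}}\def\Ext{\on{Ext}}
\def\MS{\on{SS}}\def\Id{\on{Id}}\def\re{\on{Re}}

\title{Perverse sheaves over complex arrangements\\ and stratified varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kapranov and Schechtman described the perverse sheaves on a complexified real
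hyperplane arrangement by linear algebra data. We give a description which needs
neither real equations nor hyperplanes. For any conic algebraic Lagrangian
$\Lambda\subset T^*\CC^n$, a perverse sheaf with microsupport in $\Lambda$ is the same
as a vector space with finitely many flags, certain pairs of which are in a prescribed
relative position. This covers all Whitney stratified quasi-projective varieties, and
gives an explicit double quiver for every complex linear arrangement. We also show that
a monomial description, normalized as in the real case, can exist only if the matroid
of the arrangement is orientable.
\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\noindent{\bf (0.1)} Let $\kk$ be a field, and let $\Perv(X,\Sc)$ be the category of
perverse sheaves of $\kk$-vector spaces on a complex algebraic variety $X$ with an
algebraic Whitney stratification $\Sc$. Induction on the strata \cite{MV,GMV} shows that
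this category can be expressed through linear algebra, but gives no closed form for the
answer. Kapranov and Schechtman \cite[Th.~8.1]{KSch} found a closed form when $\Sc$ comes
from an arrangement of hyperplanes in $\CC^n$ with {\em real} equations: a double quiver
on the set of real faces, with monomial relations.

The later versions of their theorem \cite{KSch2,Ba}, including the recent treatment at the
level of derived categories \cite{DHST}, all use the real structure. For complex
arrangements, the quivers of \cite{KhS,KhV} describe special classes of
$\mathcal D$-modules, such as the non-resonant ones. For general stratifications, the
microlocal description of \cite{GMV2} is valid away from codimension two in the
conormal variety. We know of no closed description of the whole category for all complex
arrangements.

\vskip .3cm
\noindent{\bf (0.2)} We give such a description for an arbitrary stratification. Let
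$V=\CC^n$, and let $\Lambda\subset T^*V$ be a closed conic algebraic Lagrangian subvariety,
for instance the union of the conormal bundles of the strata. Let $\Perv_\Lambda(V)$ be the
category of perverse sheaves with microsupport in $\Lambda$. Choose a generic complex
quadratic form $q$ on $V$. For generic $u\in V$ the function $z\mapsto q(z-u)$ has a fixed
number $N$ of critical points relative to $\Lambda$. Let $h_1(u)>\dots>h_N(u)$ be the real
parts of the critical values. We use the following finite data.
\begin{itemize}
\item[(1)] The {\em chambers}: the connected components of the set of $u$ for which there
are $N$ distinct numbers $h_j(u)$.
\item[(2)] For each wall between two chambers, the partition of $\{1,\dots,N\}$ into
intervals $(a,b]$, called {\em blocks}, which records the $h_j$ that agree on the wall.
\end{itemize}
Our main result, Theorem \ref{thm:main}, identifies $\Perv_\Lambda(V)$ with the category of
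finite-dimensional vector spaces $E$ carrying a flag
$0=E^A_0\subset E^A_1\subset\dots\subset E^A_N=E$ for each chamber $A$, subject to one
condition.

\vskip .2cm
\noindent{\bf Opposition:} {\em If $(a,b]$ is a block of a wall between $A$ and $B$, then}
\[
E^A_j\cap E^B_{a+b-j}=E^A_a=E^B_a,\qquad E^A_j+E^B_{a+b-j}=E^A_b=E^B_b
\qquad(a\le j\le b).
\]
Nothing is imposed where walls meet, or where critical points collide. The theorem applies
to $\Perv(X,\Sc)$ for every quasi-projective or smooth $X$ (Corollary \ref{cor:varieties}).

\vskip .3cm
\noindent{\bf (0.3)} For arrangements the result compares with \cite{KSch} as follows.

\vskip .2cm
\noindent{\bf (a)} Each flat carries one critical point, the $q$-orthogonal projection
of $u$, so the chambers are cut out by explicit real quadrics. For linear arrangements the
flags split canonically. This gives a double quiver with relations for any complex
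arrangement of hyperplanes, or of subspaces (Theorem \ref{thm:quiver}). Four of the flags
already determine the perverse sheaf (Corollary \ref{cor:four}).

\vskip .2cm
\noindent{\bf (b)} For a real arrangement, $E$ is the space $E_0$ of \cite{KSch}, and the
spaces $E_C$ are its quotients by members of our flags (Proposition \ref{prop:real}). In that
case the quiver of \cite{KSch} is smaller than ours and depends only on the oriented
matroid. Our chambers depend on the equations and on $q$.

\vskip .2cm
\noindent{\bf (c)} Our relations are not monomial, and there is an obstruction to making
them so. If a monomial description treats the constant sheaves on flats as that of
\cite{KSch} does, then the matroid of the arrangement is orientable
(Theorem \ref{thm:orient}). So there is no such description for the nine planes
$(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$. We do not know whether the hypothesis on constant sheaves
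can be dropped.

\vskip .3cm
\noindent{\bf (0.4)} In place of a Cousin resolution we use Tamarkin's Fourier transform
\cite{Ta,GS}, twisted by $q$. It turns $\Lambda$ into a finite branched cover of $V$, and a
perverse sheaf into a quotient of a constant sheaf on $V\times\RR$. The main point is that
such a quotient is governed by what happens in real codimension one. We deduce this from a
Lipschitz estimate and the involutivity theorem of Kashiwara and Schapira.

The flags are analogs of the Stokes filtrations of Deligne and Malgrange. Stokes data of
the untwisted Fourier transform are studied in \cite{DHMS,IT}, and the four flags in (a) have
the form of the Stokes data of pure Gaussian type in one variable \cite{Sa,Ho}. For a block
of size two, opposition is the crossing condition for Legendrian fronts \cite{STZ}. The
number $N$ is a sum of Euclidean distance degrees \cite{DHOST}.

\section{Generalities}

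\noindent{\bf A. Microsupport.} We write $D^b(X)$ for the bounded derived category of
sheaves of $\kk$-vector spaces on $X$, and $\MS$ for the microsupport. A complex covector is
identified with its real part. Perversity is normalized so that $\kk_Y[\dim_\CC Y]$ is
perverse for smooth $Y$. Besides the standard estimates of \cite[\S5.4]{KS} we use four facts.

\begin{itemize}
\item[(S1)] Let $Y$ be an open ball. If all covectors in the microsupport of
$\Gc\in D^b(X\times Y)$ have zero $Y$-component, then $\Gc$ is a pullback from $X$
\cite[Props.~5.4.5, 2.7.8]{KS}.

\item[(S2)] Let $p:X\times\RR^d\to X$ be the projection. If $(x;\xi)\in\MS(Rp_!\Gc)$, there
are points $(x_m,y_m;\xi_m,\eta_m)\in\MS(\Gc)$ with $(x_m;\xi_m)\to(x;\xi)$ and $\eta_m\to0$
\cite[Lem.~3.3]{Ta}, \cite[Th.~1.16]{GS}.

\item[(S3)] Let $O\subset T^*X$ be open. If a smooth function on $O$ vanishes on
$\MS(\Gc)\cap O$, then $\MS(\Gc)\cap O$ is a union of its Hamiltonian trajectories in $O$
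\cite[Th.~6.5.4, Prop.~6.5.2]{KS}.

\item[(S4)] Let $\Lambda$ be as in (0.2) and $\MS(\Fc)\subset\Lambda$. Then $\Fc$ is weakly
$\CC$-constructible. Call $\lambda\in\Lambda$ {\em generic} if $\Lambda=T^*_YV$ near
$\lambda$ for a complex submanifold $Y$. Let $D^b(V;\lambda)$ be the quotient of $D^b(V)$ by
the complexes whose microsupport misses $\lambda$. In this quotient
$\Fc\simeq M_Y[\dim_\CC Y]$ for a complex of vector spaces $M$, the {\em Morse complex},
which is locally independent of $\lambda$. If $\Fc$ has finite-dimensional stalks, then its
Morse complexes are finite-dimensional, and $\Fc$ is perverse if and only if they all lie in
degree $0$ \cite[Th.~8.5.5, Prop.~6.6.1, Th.~10.3.12]{KS}.
\end{itemize}

\noindent{\bf B. Sheaves with an extra variable.} Points of $T^*(V\times\RR)$ are written
$(u,t;\xi,\tau)$. Tamarkin's category $\Tc\subset D^b(V\times\RR)$ is the full subcategory of
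the $\Gc$ such that
\begin{equation}\label{eq:T}
R\Gamma_c\bigl(\{u\}\times(-\infty,t),\Gc\bigr)=0\quad\text{for all }(u,t).
\end{equation}
Equivalently, $\Gc*\kk_{[0,\infty)}\to\Gc$ is an isomorphism, where $*$ is convolution in $t$
with proper supports. Applying (S2) to this convolution gives
\begin{equation}\label{eq:tau}
\MS(\Gc)\subset\{\tau\ge0\}\quad\text{for }\Gc\in\Tc .
\end{equation}
Put $\MS^+(\Gc)=\{(u,t,\xi):(u,t;\xi,1)\in\MS(\Gc)\}$.

\begin{lem}\label{lem:box}
The functor $\Fc\mapsto\Fc\boxtimes\kk_{[0,\infty)}$ is an equivalence from $D^b(V)$ to the
category of $\Gc\in\Tc$ with $\MS^+(\Gc)\subset\{t=0\}$. Moreover,
\[
\MS^+(\Fc\boxtimes\kk_{[0,\infty)})=\{(z,0,\zeta):(z,\zeta)\in\MS(\Fc)\}.
\]
\end{lem}

\noindent{\sl Proof:} The functor is fully faithful by \cite[Prop.~2.7.8]{KS}. The
microsupport of $\Fc\boxtimes\kk_{(0,\infty)}$ lies in $\{\tau\le0\}$. So we may compute
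$\MS^+$ with $\Fc\boxtimes\kk_{\{0\}}$, which gives the formula.

Now let $\Gc\in\Tc$ and $\MS^+(\Gc)\subset\{t=0\}$. By \eqref{eq:tau} and (S1), $\Gc$ is
constant along the half-lines $t<0$ and $t>0$. By \eqref{eq:T} it vanishes for $t<0$, and
$R\Gamma_c(\{u\}\times[0,t),\Gc)=0$. The last equality says that $\Gc$ is constant along
$\{u\}\times[0,\infty)$. So on $V\times[0,\infty)$ it is a pullback from $V$, again by
\cite[Prop.~2.7.8]{KS}. \qed

\vskip .3cm
\noindent{\bf C. The Gaussian transform.} Let $J:V\to V^*$ be a symmetric isomorphism. Put
$q(z)=\frac12(Jz)(z)$ and $Q=\re q$. Define maps $V\times V\times\RR\to V\times\RR$ by
\[
a_\pm(z,u,t)=(z,\,t\mp Q(z-u)),\qquad p(z,u,t)=(u,t).
\]
Let $\Phi_\pm=Rp_!\,a_\pm^{-1}$ and $\Psi\Fc=\Phi_+(\Fc\boxtimes\kk_{[0,\infty)})$. Thus
\begin{equation}\label{eq:stalk}
(\Psi\Fc)_{u,t}=R\Gamma_c\bigl(\{z:Q(z-u)\le t\},\Fc\bigr).
\end{equation}
Finally, put $\chi(z,\zeta)=(z-J^{-1}\zeta,\ Q(J^{-1}\zeta),\ \zeta)$.

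\begin{prop}\label{prop:gauss}
(a) The functors $\Phi_+$ and $\Phi_-[2n]$ are mutually inverse autoequivalences of $\Tc$.

(b) For every $\Fc\in D^b(V)$ we have $\MS^+(\Psi\Fc)=\chi(\MS\Fc)$. The functor $\Psi$ is an
equivalence from $\{\Fc:\MS(\Fc)\subset\Lambda\}$ to
$\Tc_\Lambda:=\{\Gc\in\Tc:\MS^+(\Gc)\subset\chi(\Lambda)\}$.
\end{prop}

This is a variant of Tamarkin's theorem on the Fourier transform \cite{Ta}. We include the
argument.

\vskip .2cm
\noindent{\sl Proof:} (a) The $\Phi_\pm$ commute with convolution, so they preserve $\Tc$.
On $\Tc$ they are given by the kernels $\kk_{\{t\ge\pm Q(z-u)\}}$. The kernel of either
composition is the direct image with proper supports, along $u$, of the constant sheaf on
\[
\{(z,u,w,t):\ t\ge\pm(Q(z-u)-Q(u-w))\}.
\]
For $z\ne w$ the fiber is a closed half-space, which has no cohomology with compact supports.
Hence this kernel is $\kk_{\{z=w,\,t\ge0\}}[-2n]$.

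(b) Let $(u,t,\xi)\in\MS^+(\Phi_\pm\Gc)$. By (S2) there are $(u_m,t_m)\to(u,t)$ and points
$(z_m,\,t_m\mp Q(z_m-u_m);\,\zeta_m,\tau_m)\in\MS(\Gc)$ such that
\[
\tau_m\to1,\qquad\pm\tau_mJ(z_m-u_m)\to\xi,\qquad\zeta_m\mp\tau_mJ(z_m-u_m)\to0 .
\]
Then $\zeta_m\to\xi$ and $z_m\to u\pm J^{-1}\xi$. Therefore
$\MS^+(\Phi_\pm\Gc)\subset\chi_\pm(\MS^+\Gc)$, where
\[
\chi_\pm(z,s,\zeta)=(z\mp J^{-1}\zeta,\ s\pm Q(J^{-1}\zeta),\ \zeta).
\]
The maps $\chi_\pm$ are inverse to each other, so by (a) the inclusion is an equality for
$\Gc\in\Tc$. Now apply Lemma \ref{lem:box}. \qed

\section{Background on critical values, chambers and walls}\label{sec:chambers}

\noindent{\bf A. Admissible forms.} Define
\[
\rho:\Lambda\to V,\quad\rho(z,\zeta)=z-J^{-1}\zeta,\qquad
f(z,\zeta)=q(J^{-1}\zeta),\qquad h=\re f .
\]
The fiber $\rho^{-1}(u)$ is the intersection of $\Lambda$ with the graph of the differential
of $z\mapsto q(z-u)$. Its points are the critical points of (0.2), and $f$ gives the critical
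values. We call the nondegenerate form $q$ {\em admissible} if $\rho$ is proper. Since
$\Lambda$ is affine, $\rho$ is then a finite morphism.

\begin{prop}
All forms outside a proper algebraic subset are admissible.
\end{prop}

\noindent{\sl Proof:} The set $\Lambda_\infty\subset\mathbb P(V\oplus V^*)$ of points of
$\Lambda$ at infinity has dimension at most $n-1$. For a fixed point $[z:\zeta]$, the symmetric
solutions $J$ of $Jz=\zeta$ form an affine subspace of codimension $n$, or the empty set. So
for $J$ outside a proper algebraic subset, the graph of $J$ misses $\Lambda_\infty$. This graph
is the kernel of the linear map $(z,\zeta)\mapsto z-J^{-1}\zeta$. Hence no sequence going to
infinity in $\Lambda$ has bounded image under $\rho$. \qed

\vskip .2cm
From now on $q$ is admissible.

\vskip .3cm
\noindent{\bf B. Chambers and walls.} Let $D\subsetneq V$ be the image of the locus where
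$\rho$ is not \'etale. Over $V\setminus D$ the map $\rho$ is a covering, of some degree $N$.
Let $\lambda_j(u)=(z_j(u),\zeta_j(u))$ be its local sections, and put $f_j=f\circ\lambda_j$,
$h_j=\re f_j$. The form $\zeta\,dz$ vanishes on a conic Lagrangian, so
\begin{equation}\label{eq:df}
df_j=\zeta_j\,(dz_j-du)=-\zeta_j\,du .
\end{equation}
The $\zeta_j(u)$ are distinct, because $z_j=u+J^{-1}\zeta_j$. Hence $d(h_j-h_l)$ vanishes
nowhere for $j\neq l$, and $\{h_j=h_l\}$ is a smooth real hypersurface.

Let $\Omega$ be the set of $u\notin D$ at which the $h_j$ are distinct. It is open, dense and
semialgebraic. Its connected components, finite in number, are the {\em chambers}. Over a
chamber we number the sections so that $h_1>\dots>h_N$, and we put $h_0=+\infty$,
$h_{N+1}=-\infty$.

A point $u\notin\Omega\cup D$ is a {\em wall point} if all the hypersurfaces $\{h_j=h_l\}$
through $u$ have the same germ at $u$. A {\em wall} is a connected component of the set of wall
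points. Let $Z$ be the set of points of $V\setminus\Omega$ which are not wall points. It is
closed and semialgebraic. It consists of $D$ and, locally, of nowhere dense subsets of the
hypersurfaces $\{h_j=h_l\}$. So
\begin{equation}\label{eq:Z}
\dim_\RR Z\le2n-2 .
\end{equation}
Let $A$ and $B$ be the chambers on the two sides of a wall point $u$; we allow $A=B$. The
indices $j$ with a given value of $h_j(u)$ form an interval $(a,b]$ of integers, called a
{\em block}. In passing from $A$ to $B$ the order of the sections is reversed within each
block, and is otherwise unchanged.

\vskip .3cm
\noindent{\bf C. Flag systems.}

\begin{Defi}
A {\em flag system} is a finite-dimensional $\kk$-vector space $E$ with subspaces
$0=E^A_0\subset\dots\subset E^A_N=E$, not necessarily distinct, given for every chamber $A$
and satisfying the opposition condition of (0.2) at every wall point. Morphisms are linear
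maps which respect all the $E^A_j$. We denote this category by $\Flag(\Lambda,q)$.
\end{Defi}

\begin{lem}\label{lem:split}
Let $E$ be a flag system and $u_0\notin Z$. There is a decomposition $E=\bigoplus E_\lambda$,
indexed by the local sections $\lambda$ of $\rho$ near $u_0$, with the following property. For
$u$ near $u_0$ in a chamber $A$, the space $E^A_j$ is the sum of the $E_\lambda$ with the $j$
largest values of $h(\lambda(u))$.
\end{lem}

\noindent{\sl Proof:} For $u_0\in\Omega$ we split a single flag. At a wall point, the two flags
induce opposite filtrations on $E^A_b/E^A_a$ for each block $(a,b]$. So this quotient is the
direct sum of the images of $E^A_j\cap E^B_{a+b+1-j}$, $a<j\le b$. Lift these summands to $E$.
\qed

\section{Perverse sheaves and their flags}

\noindent{\bf A. The structure of the transform.} Let
$\Sigma\subset T^*(V\times\RR)$ be the union of the zero section and of the covectors
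$(u,t;\tau\zeta,\tau)$ with $(u,t,\zeta)\in\chi(\Lambda)$ and $\tau>0$. It is closed, since
$\rho$ is proper. The {\em front} is the closed set
$\{(\rho(\lambda),h(\lambda)):\lambda\in\Lambda\}\subset V\times\RR$. It is proper over $V$,
with finite fibers. Over $V\setminus D$ the front is the union of the graphs of the $h_j$, and
by \eqref{eq:df} the nonzero covectors of $\Sigma$ are the positive multiples of $d(t-h_j)$
along these graphs.

\begin{prop}\label{prop:structure}
Let $\Gc\in\Tc_\Lambda$. Then:

(a) $\MS(\Gc)\subset\Sigma$. In particular, $\Gc$ is locally constant off the front. It
vanishes below the front.

(b) For any $(u,t)$ and small $\eps>0$, the generalization map
$\Gc_{u,t}\to\Gc_{u,t+\eps}$ is an isomorphism.

(c) The map $R\Gamma(V\times\RR,\Gc)\to\Gc_{u,t}$ is an isomorphism above the front.
\end{prop}

\noindent{\sl Proof:} Let $U\subset V$ be an open ball. Choose $c$ such that the front over $U$
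lies in $\{|t|<c\}$.

(a) By \eqref{eq:tau} and (S1), $\Gc$ is constant in $t$ on $U\times(-\infty,-c)$. So it
vanishes there, by \eqref{eq:T}. The function $\tau$ is zero on $\MS(\Gc)\setminus\Sigma$. By
(S3) this set is stable under all translations in $t$. It is therefore empty.

(b) The restriction of $\Gc$ to $\{u\}\times\RR$ is locally constant outside a finite set. The
fiber of the map in question is $R\Gamma_c(\{u\}\times[t,t+2\eps),\Gc)$, which is zero by
\eqref{eq:T}.

(c) Let $\pi:V\times\RR\to V$ be the projection. Over $U$, it is proper on the support of
$\Gc_{\{t<c\}}$, so $R\pi_*\Gc_{\{t<c\}}=0$ by \eqref{eq:T}. On $U\times[c,\infty)$ the complex
$\Gc$ is constant. Hence $R\pi_*\Gc$ is constant on $U$, with stalk $\Gc_{u,c}$. The claim
follows because $V$ is contractible. \qed

\vskip .3cm
\noindent{\bf B. Morse complexes.} For $u\in\Omega$ and $\Gc\in D^b(V\times\RR)$ put
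\[
\mu_{u,j}(\Gc)=\bigl(R\Gamma_{\{t\ge h_j\}}\Gc\bigr)_{u,h_j(u)} .
\]
Suppose that near $(u,h_j(u))$ the microsupport of $\Gc$ lies in $\Sigma$. By (S1), $\Gc$ is then
locally a pullback under $t-h_j$. This gives an exact triangle
\begin{equation}\label{eq:triangle}
\mu_{u,j}(\Gc)\longrightarrow\Gc_{u,h_j(u)}\longrightarrow\Gc_{u,h_j(u)-\eps}
\overset{+1}{\longrightarrow},
\end{equation}
and shows that $\mu_{u,j}(\Gc)$ is locally independent of $u$.

\begin{prop}\label{prop:morse}
Let $\MS(\Fc)\subset\Lambda$, let $u\in\Omega$, and suppose that $\lambda=\lambda_j(u)$ is
generic. Then $\mu_{u,j}(\Psi\Fc)$ is isomorphic to the Morse complex of $\Fc$ at $\lambda$.
\end{prop}

\noindent{\sl Proof:} By Proposition \ref{prop:gauss}(b) and \eqref{eq:df}, the functor
$\mu_{u,j}\Psi$ kills every complex whose microsupport misses $\lambda$. So it factors through
$D^b(V;\lambda)$.

Let $Y$ and $M$ be as in (S4), and $d=\dim_\CC Y$. As $\rho$ is \'etale at $\lambda$, the
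function $q(z-u)$ has a nondegenerate critical point on $Y$ at $z_j(u)$. Choose holomorphic
coordinates $x+iy$ on $Y$ in which
\[
Q(z-u)=h_j(u)+|x|^2-|y|^2 .
\]
We may replace $\Fc$ by $M_{Y_r}[d]$, where $Y_r$ is the closed ball of a small radius $r$ in
these coordinates.

The direct image defining $\Gc=\Psi(M_{Y_r})$ is proper on the support. The standard estimate
shows that nonzero covectors of $\MS(\Gc)$ over $(u',t)$ have $\tau>0$, and come from critical
points of $Q(z-u')$ on $Y_r$ or on $\partial Y_r$ with value $t$. For $u'=u$ the critical
values on $\partial Y_r$ are $h_j(u)\pm r^2$. So near $(u,h_j(u))$ only $z_j(u')$ contributes,
and \eqref{eq:triangle} applies to $\Gc$. By \eqref{eq:stalk}, $\mu_{u,j}(\Gc)$ is the
cohomology with coefficients in $M$ of the pair
\[
\bigl(Y_r\cap\{|x|^2-|y|^2\le0\},\ Y_r\cap\{|x|^2-|y|^2\le-\eps\}\bigr).
\]
This pair is homotopy equivalent to a $d$-ball with its boundary, so we get $M[-d]$. \qed

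\vskip .3cm
\noindent{\bf C. The flags determine a perverse sheaf.} Let $\Fc\in\Perv_\Lambda(V)$. Put
$\Gc=\Psi\Fc$ and $E=H^0(V\times\RR,\Gc)$.

\begin{prop}\label{prop:quotient}
The space $E$ is finite-dimensional, $\Gc$ is a sheaf in degree $0$, and the map
$E_{V\times\RR}\to\Gc$ is surjective.
\end{prop}

\noindent{\sl Proof:} Generic points are dense in $\Lambda$. So by (S4) and Proposition
\ref{prop:morse}, every $\mu_{u,j}(\Gc)$ is a finite-dimensional space in degree $0$. Let
$u\in\Omega$. Going up from $t\ll0$ and using \eqref{eq:triangle}, we see that each $\Gc_{u,t}$
is a finite-dimensional space in degree $0$, and that the maps
$\Gc_{u,h_j(u)}\to\Gc_{u,h_j(u)-\eps}$ are surjective. By Proposition \ref{prop:structure}(b)
and (c), $E$ is finite-dimensional and maps onto each $\Gc_{u,t}$.

An arbitrary point $(u,t)$ can be moved up off the front, and then off the front to a nearby
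point over $\Omega$. By Proposition \ref{prop:structure}(b) and (a), this changes neither the
stalk nor the map from $E$. \qed

\vskip .2cm
Let $\Kc\subset E_{V\times\RR}$ be the kernel. Define
\begin{equation}\label{eq:flags}
E^A_j=\Kc_{u,t},\qquad u\in A,\quad h_{j+1}(u)<t<h_j(u).
\end{equation}
These points $(u,t)$ form a connected set disjoint from the front, so $E^A_j$ is well defined.
The quotient $E^A_j/E^A_{j-1}$ is the Morse complex of $\Fc$ along $\lambda_j$.

\begin{prop}\label{prop:ff}
Morphisms $\Fc\to\Fc'$ in $\Perv_\Lambda(V)$ correspond bijectively to linear maps $E\to E'$
which respect the flags \eqref{eq:flags}.
\end{prop}

\noindent{\sl Proof:} By Proposition \ref{prop:gauss} they correspond to morphisms of sheaves
$\Gc\to\Gc'$. Both sheaves are generated by their spaces of global sections $E$, $E'$. So such
a morphism is the same as a linear map $E\to E'$ taking each $\Kc_{u,t}$ into $\Kc'_{u,t}$. By
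the last paragraph of the preceding proof, it suffices to check this over $\Omega$ and off the
front. \qed

\section{Equivalence of categories}

\noindent{\bf A. The main result.}

\begin{thm}\label{thm:main}
Let $\Lambda\subset T^*\CC^n$ be a closed conic algebraic Lagrangian subvariety, and $q$ an
admissible quadratic form. Then $\Fc\mapsto(E,E^A_j)$ is an equivalence of categories
\[
\Perv_\Lambda(\CC^n)\longrightarrow\Flag(\Lambda,q).
\]
\end{thm}

By Proposition \ref{prop:ff}, it remains to show that opposition is necessary and sufficient
for a family of flags to come from a perverse sheaf.

\vskip .3cm
\noindent{\bf B. Necessity.} Let $u$ be a wall point between $A$ and $B$. Let $(a,b]$ be a
block, and $c$ the common value of the $h_l(u)$ on it. Since $\Kc$ is locally constant off the
front, Proposition \ref{prop:structure}(b) gives
\[
E^A_a=E^B_a=\Kc_{u,c+\eps}=\Kc_{u,c},\qquad E^A_b=E^B_b=\Kc_{u,c-\eps}.
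\]
This settles the cases $j=a$ and $j=b$.

Let $a<j<b$. Take a vector $v$ transverse to the wall and pointing into $A$, and restrict
$\Kc$ to the plane $\{(u+sv,t)\}$. Near $(s,t)=(0,c)$ the front consists of the curves $t=h_l$,
$a<l\le b$, with distinct slopes $\sigma_{a+1}>\dots>\sigma_b$. Choose $\sigma$ with
$\sigma_j>\sigma>\sigma_{j+1}$. We have $\MS(\Kc)\subset\Sigma$, and the plane is
non-characteristic for $\Sigma$. So $dt-\sigma\,ds$ is not in the microsupport of the
restriction at $(0,c)$. Therefore
\[
E^A_a=\Kc_{u,c}\ \overset\sim\longrightarrow\ R\Gamma(\Delta,\Kc),
\]
where $\Delta$ is the part of a small disc around $(0,c)$ on which $t<c+\sigma s$.

The curves cut $\Delta$ into sectors. From one end to the other, the stalks of $\Kc$ on the
sectors are
\[
E^A_j\subset E^A_{j+1}\subset\dots\subset E^A_b=E^B_b\supset\dots\supset E^B_{a+b-j}.
\]
The stalk on a separating curve is the smaller of its two neighbors, by Proposition
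\ref{prop:structure}(b). So $R\Gamma(\Delta,\Kc)$ is the complex
$E^A_j\oplus E^B_{a+b-j}\to E^A_b$, placed in degrees $0$ and $1$, whose differential is the
difference of the inclusions. Its $H^0$ is $E^A_a$ and its $H^1$ is zero. These are the two
required equalities.

\vskip .3cm
\noindent{\bf C. Sufficiency: construction of the sheaf $\Gc$.} Let $E$ be a flag system. Fix a
Euclidean norm on $V$. For $0\ne e\in E$ and $u$ in a chamber $A$, put
\[
\nu_e(u)=h_j(u),\qquad\text{where }e\in E^A_j\setminus E^A_{j-1}.
\]
Put also $\nu_0=+\infty$. There are only finitely many different functions $\nu_e$, and those
with $e\neq0$ are semialgebraic.

\begin{lem}\label{lem:lip}
For $e\ne0$ the function $\nu_e$ extends continuously to $V$. On an open ball $U$ the extension
is Lipschitz with constant $C=\sup\{|\zeta|:(z,\zeta)\in\rho^{-1}(U)\}<\infty$.
\end{lem}

\noindent{\sl Proof:} Near a point outside $Z$, write $e=\sum e_\lambda$ as in Lemma
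\ref{lem:split}. Then
\begin{equation}\label{eq:min}
\nu_e=\min\{h\circ\lambda:\ e_\lambda\ne0\}.
\end{equation}
So $\nu_e$ extends to $V\setminus Z$, and is locally $C$-Lipschitz on $U\setminus Z$ by
\eqref{eq:df}. Let $u\in U\setminus Z$. By \eqref{eq:Z}, the segment $[u,u']$ misses $Z$ for a
dense set of $u'\in U$. Hence $|\nu_e(u)-\nu_e(u')|\le C|u-u'|$ for all
$u,u'\in U\setminus Z$, and the lemma follows. \qed

\vskip .2cm
The relations $\nu_{e+e'}\ge\min(\nu_e,\nu_{e'})$ and $\nu_{ce}=\nu_e$, $c\in\kk^*$, hold on $V$
by continuity. Thus
\[
\Kc_{u,t}=\{e\in E:\ t<\nu_e(u)\}
\]
is a subspace of $E$. The condition $e\in\Kc_{u,t}$ is open in $(u,t)$, so these subspaces are
the stalks of a subsheaf $\Kc\subset E_{V\times\RR}$. Put $\Gc=E_{V\times\RR}/\Kc$.

The sheaf $\Gc$ is constant on the pieces of a finite semialgebraic partition. On each line
$\{u\}\times\RR$ it is a direct sum of sheaves $\kk_{[c,\infty)}$, so $\Gc\in\Tc$. By
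\eqref{eq:min}, locally over $V\setminus Z$ it is the direct sum of the constant sheaves with
stalks $E_\lambda$ on the sets $\{t\ge h\circ\lambda\}$. Therefore
\begin{equation}\label{eq:offZ}
\MS(\Gc)\subset\Sigma\quad\text{over }V\setminus Z .
\end{equation}

\vskip .1cm
\noindent{\bf D. The microsupport of $\Gc$ over $Z$.}

\begin{lem}\label{lem:cone}
Let $U$ and $C$ be as in Lemma \ref{lem:lip}. Over $U$ we have
$\MS(\Gc)\subset\{|\xi|\le C\tau\}$.
\end{lem}

\noindent{\sl Proof:} Compose all the $\nu_e$ with the nearest point retraction of $V$ onto
$\overline U$. They become $C$-Lipschitz on $V$, and $\Gc$ is unchanged over $U$. Let $v\in V$
satisfy $C|v|<1$. Along any line with direction $(v,1)$, each function $t-\nu_e(u)$, $e\ne0$,
increases strictly from $-\infty$ to $+\infty$. So on such a line $\Gc$ is a direct sum of
sheaves $\kk_{[c,\infty)}$. This means that the pullback of $\Gc$ under
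$(u,t)\mapsto(u+tv,t)$ lies in $\Tc$. By \eqref{eq:tau}, $\tau+\re\xi(v)\ge0$ on $\MS(\Gc)$. Now
let $v$ vary. \qed

\begin{prop}\label{prop:remove}
The inclusion $\MS(\Gc)\subset\Sigma$ holds over all of $V$.
\end{prop}

\noindent{\sl Proof:} Among the closed semialgebraic sets $Z'\subset Z$ such that the inclusion
holds over $V\setminus Z'$, choose one of least dimension. Such sets exist by \eqref{eq:offZ}.
Suppose that $Z'$ is not empty. Outside a closed semialgebraic subset of smaller dimension it is
a smooth manifold. By minimality there is a covector
$(u,t;\xi,\tau)\in\MS(\Gc)\setminus\Sigma$ with $u$ a smooth point of $Z'$. By Lemma
\ref{lem:cone} and \eqref{eq:tau}, $\tau>0$.

By \eqref{eq:Z} there are smooth real functions $g_1,g_2$ near $u$ which vanish on $Z'$ and have
independent differentials. Over a neighborhood of $u$, every linear combination $g$ of $g_1$ and
$g_2$ vanishes on $\MS(\Gc)\setminus\Sigma$. The Hamiltonian flow of $g$ fixes $u,t,\tau$ and
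translates $\xi$ by multiples of $dg(u)$. Consider the affine plane
\[
\Pi=\{(u,t;\ \xi+s_1dg_1(u)+s_2dg_2(u),\ \tau):\ s_1,s_2\in\RR\}.
\]
It meets $\Sigma$ in a finite set, because $\rho^{-1}(u)$ is finite. So any two points of
$\Pi\setminus\Sigma$ are joined by a broken line in $\Pi\setminus\Sigma$. By (S3), the whole of
$\Pi\setminus\Sigma$ lies in $\MS(\Gc)$. This contradicts Lemma \ref{lem:cone}. \qed

\vskip .3cm
\noindent{\bf E. End of the proof of Theorem \ref{thm:main}.} We have shown that
$\Gc\in\Tc_\Lambda$. By Proposition \ref{prop:gauss}, $\Gc\simeq\Psi\Fc$ with
$\MS(\Fc)\subset\Lambda$, and
\[
\Fc_z\simeq(\Phi_-\Gc)_{z,0}[2n]=R\Gamma_c\bigl(\{(u,t):t=Q(u-z)\},\Gc\bigr)[2n].
\]
This is finite-dimensional, since $\Gc$ is semialgebraically constructible. By
\eqref{eq:triangle}, $\mu_{u,j}(\Gc)=E^A_j/E^A_{j-1}$ for $u\in A$. So the Morse complexes of
$\Fc$ lie in degree $0$ on a dense subset of $\Lambda$, by Proposition \ref{prop:morse}, and
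hence at all generic points. By (S4), $\Fc$ is perverse. Proposition \ref{prop:structure}(c)
identifies $E$ with $H^0(V\times\RR,\Gc)$, and then \eqref{eq:flags} returns the given flags.
\qed

\vskip .3cm
\noindent{\bf F. Arbitrary stratified varieties.}

\begin{cor}\label{cor:varieties}
Let $X$ be a complex variety which is quasi-projective, or smooth and separated, and let $\Sc$ be
an algebraic Whitney stratification of $X$. There is a locally trivial bundle of affine spaces
$\pi:\widetilde X\to X$ with $\widetilde X$ a closed subvariety of some $\CC^n$. For
$\Lambda=\bigcup_{S\in\Sc}T^*_{\pi^{-1}S}\CC^n$ and any admissible $q$,
\[
\Perv(X,\Sc)\simeq\Flag(\Lambda,q).
\]
\end{cor}

\noindent{\sl Proof:} The existence of $\pi$ is the theorem of Jouanolou and Thomason
\cite[\S4]{We}. The fibers are contractible and lie in the strata $\pi^{-1}S$. So the inverse
image, shifted by the fiber dimension, identifies $\Perv(X,\Sc)$ with
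$\Perv(\widetilde X,\pi^{-1}\Sc)$, by \cite[Prop.~2.7.8]{KS}. A complex Whitney stratification is
a $\mu$-stratification \cite{Te,Tr}. Hence $\Lambda$ is closed, and a complex has microsupport in
$\Lambda$ exactly when it is supported on $\widetilde X$ and is locally constant on the strata
\cite[Prop.~8.4.1]{KS}. Thus $\Perv(\widetilde X,\pi^{-1}\Sc)=\Perv_\Lambda(\CC^n)$. \qed

\section{The double quiver of a complex arrangement}\label{sec:arr}

\noindent{\bf A. Chambers.} Let $\Hc$ be a finite arrangement of complex linear hyperplanes, or
of linear subspaces, in $V$. Let $\Lc$ be the set of its flats, including $V$. The perverse
sheaves constructible with respect to $\Hc$ form the category
$\Perv(V,\Hc)=\Perv_\Lambda(V)$, where $\Lambda=\bigcup_{L\in\Lc}T^*_LV$.

A form $q$ is admissible exactly when it is nondegenerate on each flat. Let $P_L$ be the
$q$-orthogonal projector onto $L$. The sections of $\rho$ are indexed by $\Lc$, and
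\[
f_L(u)=q(u-P_Lu),\qquad h_L=\re f_L .
\]
The chambers are the components of the complement of the real quadrics $\{h_L=h_M\}$, $L\ne M$.
(This much holds for affine arrangements too.) We write $L<_AM$ if $h_L>h_M$ on $A$, and we put
$E^A_L=E^A_j$ if $L$ is the $j$th flat in this order. Since $f_L(iu)=-f_L(u)$, multiplication by
$i$ permutes the chambers and the walls, and $<_{iA}$ is the reverse of $<_A$.

We impose one more condition on $q$:
\begin{equation}\label{eq:generic}
(P_L-P_M)^2\ne0\quad\text{for }L\ne M .
\end{equation}
For each pair $L,M$ this is a Zariski open condition. It is satisfied if a basis of $V$
containing bases of $L$ and $M$ is orthonormal. So \eqref{eq:generic} holds for generic $q$.

\begin{lem}
Under \eqref{eq:generic}, every block has at most two elements.
\end{lem}

\noindent{\sl Proof:} Let $L,M,M'$ be distinct members of a block. Put $g=f_M-f_L$ and
$g'=f_{M'}-f_L$. On the wall $dg'=c\,dg$ for a real function $c$, and then $g'=cg$ there by
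Euler's identity. The holomorphic form $g\,dg'-g'dg$ thus vanishes at all points of a real
hypersurface, so it is zero. Hence $g'=cg$ on $V$ for a constant $c\ne0,1$. This means that
$P_{M'}=P_L+c(P_M-P_L)$. All three operators are idempotent, which gives
$(c^2-c)(P_M-P_L)^2=0$, a contradiction. \qed

\vskip .2cm
Call two chambers {\em adjacent} if they lie on the two sides of a wall point. Their orders then
differ by disjoint transpositions of consecutive flats. By \eqref{eq:Z}, any two chambers are
joined by a chain of adjacent ones.

\vskip .3cm
\noindent{\bf B. Splitting the flags.} For a flag system put $E_{A,L}=E^A_L\cap E^{iA}_L$. We say
that a decomposition $E=\bigoplus E_L$ {\em splits} the flag of $B$ if
$E^B_L=\bigoplus_{M\le_BL}E_M$ for all $L$. By \eqref{eq:Z}, the circle $\{e^{i\theta}u\}$ misses
$Z$ for a dense set of $u$. The next lemma is the usual splitting argument for Stokes filtrations.

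\begin{lem}\label{lem:quarter}
We have $E=\bigoplus_LE_{A,L}$. If the circle through $u\in A$ misses $Z$, this decomposition
splits the flag of each chamber met by the arc $\{e^{i\theta}u:0\le\theta\le\pi/2\}$.
\end{lem}

\noindent{\sl Proof:} On the arc, $h_L-h_M=\re\bigl(e^{2i\theta}(f_L-f_M)(u)\bigr)$. So each pair
of flats is transposed exactly once. Let $A=A_0,\dots,A_r=iA$ be the chambers met, in order.
Suppose that $\bigoplus E_L$ splits the flags of $A_0,\dots,A_{m-1}$. Let $L,M$ be transposed at
the next wall, with $L$ preceding $M$ in $A_{m-1}$, and hence in all earlier chambers. By
opposition, the new member of the flag is the sum of the preceding member and the graph of a
linear map $E_M\to E_L$. Replace $E_M$ by this graph, for each such pair. The new decomposition
splits the flags of $A_0,\dots,A_m$.

In the end we get a decomposition which splits all these flags. The orders of $A$ and $iA$ are
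reverse to each other, so its summands are the $E_{A,L}$. \qed

\vskip .3cm
\noindent{\bf C. The quiver and its relations.} Consider diagrams of finite-dimensional spaces
$E$ and $E_{A,L}$, where $A$ is a chamber and $L\in\Lc$, with maps
\[
\gamma_{A,L}:E\longrightarrow E_{A,L},\qquad\delta_{A,L}:E_{A,L}\longrightarrow E .
\]
Put $\phi^{LM}_{AB}=\gamma_{B,M}\,\delta_{A,L}$. We impose three conditions.
\begin{enumerate}
\item[(Dec)] $\phi^{LL}_{AA}=\Id$, $\ \phi^{LM}_{AA}=0$ for $L\ne M$, and
$\sum_L\delta_{A,L}\gamma_{A,L}=\Id_E$.
\item[(Van)] $\phi^{LM}_{AB}=0$ if $A,B$ are adjacent and order the pair $L\ne M$ in the same
way. Also, $\phi^{LM}_{A,iA}=0$ if $M<_AL$.
\item[(Inv)] $\phi^{LL}_{AB}$ is invertible if $A,B$ are adjacent.
\end{enumerate}

\begin{thm}\label{thm:quiver}
For any complex linear arrangement $\Hc$, and any admissible $q$ satisfying \eqref{eq:generic},
$\Perv(V,\Hc)$ is equivalent to the category of diagrams satisfying (Dec), (Van) and (Inv).
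\end{thm}

\noindent{\sl Proof:} We compare these diagrams with flag systems. A diagram satisfying (Dec) is
a space $E$ with a decomposition $\bigoplus_LE_{A,L}$ for each $A$. For a block $\beta$ of a wall
between $A$ and $B$, put $E_{A,\beta}=\bigoplus_{L\in\beta}E_{A,L}$. The first part of (Van) says
that $E_{A,\beta}=E_{B,\beta}$ for all blocks. Given this, for $\beta=\{L<_AM\}$ the invertibility
of $\phi^{LL}_{AB}$ and of $\phi^{MM}_{AB}$ means, respectively, that
\begin{equation}\label{eq:two}
E_{A,L}\oplus E_{B,M}=E_{A,\beta},\qquad E_{A,M}\oplus E_{B,L}=E_{A,\beta}.
\end{equation}
For a block with one element, invertibility is automatic.

Start with a flag system, and take the decompositions of Lemma \ref{lem:quarter}. If
$\beta=(a,b]$, then
\[
E_{A,\beta}=E^A_b\cap E^{iA}_{N-a}=E^B_b\cap E^{iB}_{N-a}=E_{B,\beta}.
\]
The equalities \eqref{eq:two} are the opposition conditions for $(A,B)$ and for $(iA,iB)$. The
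second part of (Van) is the inclusion $E_{A,L}\subset E^{iA}_L$.

Conversely, start with a diagram and put $E^A_L=\bigoplus_{M\le_AL}E_{A,M}$. Opposition follows
from $E_{A,\beta}=E_{B,\beta}$ and \eqref{eq:two}. The second part of (Van) gives
$\bigoplus_{M\ge_AL}E_{A,M}\subset E^{iA}_L$. This is an equality, since by (Inv) the dimension of
$E_{A,M}$ does not depend on $A$. Hence $E^A_L\cap E^{iA}_L=E_{A,L}$.

The two constructions are thus mutually inverse, and a linear map respects all the flags if and
only if it respects all the decompositions. Now apply Theorem \ref{thm:main}. \qed

\begin{cor}\label{cor:four}
Fix a chamber $A$. The functor which sends $\Fc\in\Perv(V,\Hc)$ to the space $E$ with the four
flags of $A$, $iA$, $-A$, $-iA$ is fully faithful.
\end{cor}

\noindent{\sl Proof:} Let $B$ be adjacent to $A$. Choose a wall point between them at which the
complex numbers $f_L$ are distinct. The circle through it is transverse to the wall. Taking a
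nearby circle which misses $Z$, we find an arc as in Lemma \ref{lem:quarter} which meets $B$ and
goes from $A$ to $iA$, or from $-iA$ to $A$. By that lemma, applied to this arc and its rotations,
the members of the flags of the $i^mB$ are sums of intersections of members of the flags of the
$i^mA$, by formulas which do not depend on $\Fc$. So a linear map which respects the latter four
flags respects the former four. By induction it respects all flags. \qed

\section{Monomial descriptions and orientability}

\noindent{\bf A. The statement.} Let $\Hc$ be an arrangement of complex linear hyperplanes with
intersection $0$. Put $S_L=\kk_L[\dim L]$ for $L\in\Lc$.

A quiver with conditions of the form ``two paths are equal'' and ``a path is invertible'' presents
a small category $\Pc$. So by a {\em monomial description} we mean a $\kk$-linear equivalence of
$\Perv(V,\Hc)$ with the category of functors from a small category $\Pc$ to finite-dimensional
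vector spaces. Such functors can be tensored objectwise. We call the description {\em normalized}
if $S_V$ corresponds to the constant functor $\kk$, and
\[
S_L\otimes S_M\simeq S_{L\cap M}\qquad(L,M\in\Lc).
\]
The description of \cite{KSch} is normalized. There $S_L$ has the space $\kk$ at the faces
contained in $L$, identity maps between these spaces, and $0$ at all other faces.

\begin{thm}\label{thm:orient}
If $\Perv(V,\Hc)$ has a normalized monomial description over some field $\kk$, then the matroid of
$\Hc$ is orientable.
\end{thm}

For the nine planes $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$ in $\CC^3$, each line of intersection lies on
three of the planes. By the Sylvester--Gallai theorem for oriented matroids
\cite[Ch.~6]{BLSWZ}, this matroid is not orientable. So this arrangement has no normalized
monomial description.

For the rest of the section we fix a normalized monomial description.

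\vskip .3cm
\noindent{\bf B. Extensions.} For flats $M\subset L$ of relative codimension $d$,
\begin{equation}\label{eq:ext}
\Ext^1(S_L,S_M)=H^{1-d}(M,\kk),
\end{equation}
which is $\kk$ for $d=1$ and zero otherwise. For $H\in\Hc$ let $r_H\in\Ext^1(S_V,S_H)$ be the class
of the restriction map $\kk_V\to\kk_H$.

\begin{lem}\label{lem:cross}
If $L\not\subset H$, then $r_H\otimes S_L\in\Ext^1(S_L,S_{L\cap H})$ is not zero.
\end{lem}

\noindent{\sl Proof:} Let $d=\on{codim}L$. Let $g\in\Ext^d(S_L,S_V)$ be the Yoneda product, in
$\Perv(V,\Hc)$, of the Gysin classes along a maximal chain of flats from $L$ to $V$. The tensor
product is exact in both variables and has unit $S_V$. Hence
\[
r_H\circ g=\pm(S_H\otimes g)\circ(r_H\otimes S_L).
\]
The image of the left side in $D^b(V)$ is the restriction to $H$ of the Thom class of $L$. By
transversality this is the Thom class of $L\cap H$ in $H$, which is not zero. \qed

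\vskip .2cm
We now compute extensions in terms of $\Pc$. The computation is modeled on that of the quiver of a
left regular band; see \cite{MSS}.

Since $S_L\otimes S_L\simeq S_L$, the spaces $S_L(w)$, $w\in\Pc$, have dimension at most one. In
each nonzero one, take as basis the nonzero vector $e$ with $e\otimes e\mapsto e$. A morphism $f$ of
$\Pc$ then acts by a scalar $\omega_L(f)\in\{0,1\}$, and
\[
\omega_L(gf)=\omega_L(g)\omega_L(f),\qquad\omega_L\omega_M=\omega_{L\cap M},\qquad\omega_V=1 .
\]
Let $\Pc_L$ be the subcategory formed by the objects with $S_L(w)\neq0$ and the morphisms with
$\omega_L=1$. It is connected, as $S_L$ is indecomposable.

Let $M\subset L$. An extension of $S_L$ by $S_M$ is given by a cocycle, that is, by scalars
$c(f)\in\on{Hom}(S_L(w),S_M(w'))$ for $f:w\to w'$, such that
\begin{equation}\label{eq:cocycle}
c(gf)=\omega_M(g)c(f)+c(g)\omega_L(f).
\end{equation}
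The coboundaries are $c(f)=\alpha(w')\omega_L(f)-\omega_M(f)\alpha(w)$, where $\alpha$ is a function
supported on the objects of $\Pc_M$. Tensoring with $S_{L'}$ multiplies $c$ by $\omega_{L'}$.

For $M\subsetneq L$, let $X(L,M)$ be the set of morphisms of $\Pc_L$ which are not in $\Pc_M$ but
whose target is in $\Pc_M$. We divide it into {\em classes} by the equivalence relation generated by
\[
f\sim gf\quad(g\in\Pc_M),\qquad f\sim fg\quad(g\in\Pc_L).
\]

\begin{lem}\label{lem:classes}
The set $X(L,M)$ has at most two classes if $\dim L/M=1$, and at most one class if $\dim L/M\ge2$.
\end{lem}

\noindent{\sl Proof:} A function on the classes, extended by zero to all morphisms, satisfies
\eqref{eq:cocycle}. A coboundary vanishes on $\Pc_M$ only if $\alpha$ is constant on the connected
category $\Pc_M$. So such a function is a coboundary if and only if it is constant on $X(L,M)$. Now
use \eqref{eq:ext}. \qed

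\vskip .3cm
\noindent{\bf C. Proof of Theorem \ref{thm:orient}.}

\vskip .2cm
\noindent{\sl Step 1: Signs.} Let $c$ be a cocycle for $r_H$. Since $r_H\otimes S_H$ lies in
$\Ext^1(S_H,S_H)=0$, we can subtract a coboundary so that $c$ vanishes on $\Pc_H$. Then $c$ is
supported on $X(V,H)$, and by \eqref{eq:cocycle} it is constant on the classes. As $r_H\ne0$, there
are exactly two classes, and $c$ separates them. Label them $+$ and $-$. For a morphism $f$ with
target in $\Pc_H$, let $s_H(f)$ be $0$ if $f\in\Pc_H$, and the label of its class otherwise.

Let $L\not\subset H$. The cocycle $c\,\omega_L$ is the restriction of $c$ to $X(L,L\cap H)$. By
Lemmas \ref{lem:cross} and \ref{lem:classes},
\begin{equation}\label{eq:sep}
X(L,L\cap H)\text{ has exactly two classes, and }s_H\text{ separates them.}
\end{equation}

\noindent{\sl Step 2: Flats of dimension one.} Let $\ell$ be such a flat. For $f\in X(\ell,0)$ we
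have $s_H(f)=0$ exactly when $H\supset\ell$. By \eqref{eq:sep}, the vector $(s_H(f))_{H\in\Hc}$ takes
two opposite values $\pm\sigma_\ell$ on $X(\ell,0)$. The supports of the $\sigma_\ell$ are the
cocircuits of the matroid of $\Hc$.

By \cite[Th.~3.6.1]{BLSWZ}, a choice of two opposite signings of each cocircuit defines an oriented
matroid as soon as the elimination axiom holds for modular pairs. Here these are the pairs
$\ell,\ell'$ lying in a common two-dimensional flat $L$. So it suffices to show, for each such $L$,
that the $\pm\sigma_\ell$ with $\ell\subset L$ are the signed cocircuits of an oriented matroid of
rank two.

\vskip .2cm
\noindent{\sl Step 3: Flats of dimension two.} Let $\ell_1,\dots,\ell_m$ be the one-dimensional flats
in $L$, and choose $H_j\in\Hc$ with $H_j\cap L=\ell_j$. If $H\supset L$, then $s_H=0$ on $X(L,0)$. If
$H\cap L=\ell_j$, then $s_H=\pm s_{H_j}$ on $X(L,0)$ with a constant sign, by \eqref{eq:sep}. So we
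need only consider the coordinates $H_1,\dots,H_m$.

For $f\in X(L,0)$ the vector $s(f)=(s_{H_j}(f))_j$ has at most one zero. We regard it as a vertex or a
closed edge of the cube $[-1,1]^m$. These vertices and edges form a graph $G$. Its edges are the
$\pm\sigma_{\ell_j}$, two in each coordinate direction. We have $s(gf)=s(f)$ for $g\in\Pc_0$, and
$s(fg)$ is a face of $s(f)$ for $g\in\Pc_L$. By Lemma \ref{lem:classes}, $X(L,0)$ is a single class.
So $G$ is connected. In particular it has no isolated vertices, and $G=-G$.

Take a simple path in $G$ from a vertex $x$ to $-x$. It uses each direction an odd number of times,
and at most twice, so exactly once. After renumbering the coordinates and changing their signs, its
edges are
\[
(\underbrace{+,\dots,+}_{j-1},0,-,\dots,-),\qquad j=1,\dots,m .
\]
Together with their negatives they exhaust the edges of $G$. They are the signed cocircuits of $m$
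distinct lines through $0$ in $\RR^2$. This proves the theorem. \qed

\section{Examples and complements}

\noindent{\bf A. A point in affine space.} Let $\Lc=\{0,V\}$. Then $f_V=0$ and $f_0=q$, and each flag
amounts to a single subspace.

If $n=1$ and $q=z^2/2$, there are four chambers, the quadrants around $1,i,-1,-i$. A flag system is a
space $E$ with subspaces $U_m$, $m\in\mathbb Z/4$, such that $U_m\oplus U_{m+1}=E$. Let $\gamma_\pm$ be
the projections of $E$ onto $E_+=E/U_0$ and $E_-=E/U_2$. Two of the four conditions say that $U_1$ and
$U_3$ are the images of sections $\delta_+$ and $\delta_-$ of these projections. The other two say that
$\gamma_-\delta_+$ and $\gamma_+\delta_-$ are invertible. This is the category of \cite[\S9A]{KSch}.

If $n\ge2$, the sets $\{Q>0\}$ and $\{Q<0\}$ are connected. So there are two chambers, and a flag
system is a pair of complementary subspaces. We recover the fact that every object is the direct sum of
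a shifted constant sheaf and a skyscraper.

\vskip .3cm
\noindent{\bf B. Real arrangements.} Let $\Hc$ be the complexification of an arrangement of linear
hyperplanes in $\RR^n$ with intersection $0$, and let $q=\frac12\sum z_j^2$. This form is admissible.
It satisfies \eqref{eq:generic}, because the $P_L$ are real symmetric matrices. Let
$\iota:\RR^n\to\CC^n$ be the embedding. In our normalization of perversity, the spaces $E_C$ and the
maps $\gamma_{C'C}$ of \cite{KSch} are the stalks and the generalization maps of $\iota^!\Fc$ on the
real faces.

\begin{prop}\label{prop:real}
For $\Fc\in\Perv(V,\Hc)$ there is a natural isomorphism
$(\Psi\Fc)|_{\RR^n\times\{0\}}\simeq\iota^!\Fc$. Consequently $E_0=E$, and for any chamber $A$ whose
closure meets the face $C$,
\[
E_C\simeq E\Big/\bigoplus_{L\not\supset C}E_{A,L}.
\]
The maps $\gamma_{C'C}$ are the projections between these quotients.
\end{prop}

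\noindent{\sl Proof:} Write $z=x+iy$. The strata are stable under $(x,y)\mapsto(x,cy)$, $c>0$. So
$\iota^!\Fc\simeq R\!\re_!\Fc$ by \cite[Prop.~3.7.5]{KS}. For real $u$ we have
$(\Psi\Fc)_{u,0}=R\Gamma_c(\{|x-u|\le|y|\},\Fc)$. Restriction to the closed subset $\{x=u\}$ defines a
morphism $(\Psi\Fc)|_{\RR^n\times\{0\}}\to R\!\re_!\Fc$. The complement $\{0<|x-u|\le|y|\}$ is fibered
over the pairs $(x,y/|y|)$ into closed half-lines, on which $\Fc$ is constant. So it has no cohomology
with compact supports, and the morphism is an isomorphism.

Thus $E_C=E/\Kc_{u,0}=E/\Kc_{u,\eps}$ for $u\in C$. It remains to note that
$h_L(u)=\frac12\on{dist}(u,L)^2$ is positive exactly when $L\not\supset C$. \qed

\vskip .2cm
The remaining maps $\delta_{CC'}$ of \cite{KSch} are the transposes of the maps $\gamma_{C'C}$ for the
Verdier dual of $\Fc$; see \cite[\S4A]{KSch}.

\end{document}
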